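\documentclass[a4paper,10pt,onecolumn]{IEEEtran}
\usepackage{amssymb,amsmath,cite}
\allowdisplaybreaks
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\pr}[2]{\langle #1\rangle_{#2}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\title{\LARGE\bf The Capacity Region of the Four-Receiver Less Noisy\\
Broadcast Channel Is Not Computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that no algorithm can approximate the capacity region of
the four-receiver less noisy broadcast channel (BC), even to within
one bit per receiver. The result holds for finite alphabets and
rational transition probabilities. With two or three receivers, the
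region is given by superposition coding, as shown by K\"orner and
Marton \cite{KM} and by Nair and Wang \cite{NW}. Four is therefore
the smallest number of receivers for which the less noisy BC has no
computable characterization, single-letter or otherwise.
\end{abstract}

\section{Introduction}
When one transmitter serves several receivers, it is natural to
rank the receivers by quality and to send the messages in layers,
so that each receiver decodes the layers of all weaker receivers
before its own. How weak a notion of ranking still leads to a
formula for the best rates is one of the basic questions of
multiuser communication.

The broadcast channel (BC) and layered, or superposition, coding
were introduced in \cite{Cover}. The capacity region is known for
degraded BCs with any number of receivers \cite{Bergmans,Gallager}.
Under the weaker less noisy ordering, it is known for two receivers
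\cite{KM}, for three receivers \cite{NW}, and for interleavable
channels \cite{NW}. In all of these cases, superposition coding is
optimal. Finding the region for four or more less noisy receivers
was left open in \cite{NW}, and is Open Problem 5.1 of \cite{EGK}.
For BCs with no ordering, Marton's region has recently been shown to
be suboptimal \cite{HLL}, which excludes one formula but not all.
Undecidability is known in other settings, e.g., channels with
memory \cite{EP,Agarwal}, network coding on arbitrary graphs
\cite{Li}, and regions of entropy vectors \cite{KY,Yashfe}. There,
the memory, the network, or the number of random variables grows
with the instance.

In this paper, we consider memoryless less noisy BCs with exactly
four receivers. Our starting point is the symmetry argument that Liu
and Ulukus \cite{LU}, extending Benzel \cite{Benzel}, used for
degraded interference channels. In their argument, one input acts on
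the channel through a group. Choosing it uniformly maximizes the
output entropy of the weak receiver, while the entropies conditioned
on it do not depend on its value. That input then serves as the
auxiliary random variable of a BC. We use this device, with the
group $\{\pm1\}$, in every layer of the code. Each uniform sign
hides a chosen part of the input from the layers above it and leaves
that part intact for the layers below. This allows us to shape the
contributions of the four layers almost independently.

We construct a class of less noisy BCs on which a good code must
join its channel uses into a graph that obeys prescribed local
rules. The existence of such graphs is undecidable by the work of
Bowen, Chapman, Lubotzky and Vidick \cite{BCLV,BCV}, which builds on
\cite{MIP}. This is the only deep result that we use without proof.
We conclude that the capacity region of the four-receiver less noisy
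BC cannot be approximated by any algorithm.

\section{System Model}
A discrete memoryless BC with four receivers has a finite input
alphabet $\cX$ and finite-valued outputs $Y_1,\dots,Y_4$. The
messages $W_1,\dots,W_4$ are independent, and receiver $k$ decodes
$W_k$. The BC is less noisy if $I(U;Y_k)\geq I(U;Y_{k+1})$ for
$k=1,2,3$ and every $U\to X\to(Y_k,Y_{k+1})$. All logarithms are
natural. For positive weights $\lambda_1,\dots,\lambda_4$, let
$C_\lambda$ be the maximum of $\sum_k\lambda_kR_k$ over the capacity
region.

A \emph{scheme} of length $n$ consists of an input $X^n$ and
finite-valued $U_2,U_3,U_4$, where $U_{k+1}$ is a function of $U_k$.
We put $U_1=(U_2,X^n)$, let $U_5$ be constant, and define
\begin{align}
J=\sum_{k=1}^4\lambda_kI(U_k;Y_k^n|U_{k+1}) \label{J}
\end{align}
For a less noisy BC, $C_\lambda$ is the supremum of $J/n$ over all
$n$ and all schemes. The upper bound is Fano's inequality with
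$U_k=(W_k,\dots,W_4)$. The lower bound is superposition coding over
blocks of length $n$ \cite{NW}, since the less noisy ordering is
inherited by the $n$-letter extension.

\subsection{Probes}
For $|x|\leq1$, let
$\Phi(x)=\frac{1+x}{2}\ln(1+x)+\frac{1-x}{2}\ln(1-x)$, and for
$0<\beta\leq1$, let $\Phi_\beta(x)=2\Phi(\beta x)/\beta^2$. Then
\begin{align}
\Phi_\beta''(x)=\frac{2}{1-\beta^2x^2},\qquad
\Phi_\beta(x)\geq x^2,\qquad \Phi_1(1)-\Phi_1(x)\geq1-|x|
\label{Phi}
\end{align}
We write $\bar f$ for the mean of $f:\cX\to\mathbb{R}$ under the
distribution being discussed.

A \emph{probe} is a function $\phi:\cX\to[-1,1]$. Applying it
returns a sign $Z$ with $\E[Z|X]=\phi(X)$. Let $\nu$ assign
non-negative masses to finitely many probes, and let $\eps>0$ be
small. The \emph{$\nu$-channel} applies $\phi$ with probability
$\eps\nu(\phi)$ and outputs $(\phi,Z)$. With the remaining
probability it outputs an erasure, and we call the letter
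\emph{unobserved}. For a distribution $p$ on $\cX$, let
$F_\nu(p)=\sum_\phi\nu(\phi)\Phi(\bar\phi)$. We denote by
$\pr{f}{\beta}$ the mass $2/\beta^2$ placed on the probe $\beta f$.
Its contribution to $F_\nu$ is $\Phi_\beta(\bar f)$.

Let $D_\nu(U)$ be the average divergence between the law of the $n$
outputs given $U$, and the law they would have if all signs were
independent and fair. If $U'$ is a function of $U$, then
$I(U;Y^n|U')=D_\nu(U)-D_\nu(U')$. Let $p_i^{U,\nu}$ be the law of
$X_i$ given $U$ and the outputs at all letters other than $i$. By
the chain rule, the masses used at letter $i$ enter $D_\nu(U)$ only
through the term $\eps\E F_\nu(p_i^{U,\nu})$. Hence, along a segment
$\nu(s)$ with derivative $\dot\nu$,
\begin{align}
\frac{d}{ds}D_{\nu(s)}(U)=\eps\sum_i\E
F_{\dot\nu}\big(p_i^{U,\nu(s)}\big) \label{deriv}
\end{align}
This is the usual derivative formula behind area theorems
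\cite{MMU}. For convex $F$, Jensen's inequality shows that
$\E F(p_i^{U,\nu})$ cannot increase when $U$ is replaced by a
function of $U$, or the channel by a degraded version. Applying this
in (\ref{deriv}) along $s\nu$ gives
\begin{align}
D_{a\nu}(U)\leq aD_\nu(U),\qquad 0\leq a\leq1 \label{thin}
\end{align}
We write $\nu\succeq\nu'$ if $F_\nu-F_{\nu'}$ is convex. By Jensen's
inequality, the $\nu$-channel is then less noisy than the
$\nu'$-channel; see \cite{vanDijk}.

We need a second derivative formula. For functions $a$ on
$\mathbb{R}$ and $f$ on $\cX$, let $\bar f_i$ be the mean of $f$
under $p_i^{U_4,\nu(s)}$. Then
\begin{align}
\frac{d}{ds}\sum_i\E a(\bar f_i)=\eps\sum_{i\neq j}\sum_\phi
\dot\nu(\phi)\,\E\bigg[a\bigg(\bar f+
\frac{Z\Cov(f(X_i),\phi(X_j))}{1+Z\bar\phi}\bigg)-a(\bar f)\bigg]
\label{gen}
\end{align}
On the right, $\bar f$, $\bar\phi$ and the covariance are
conditioned on $U_4$ and the outputs at letters other than $i,j$,
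and $Z=z$ with probability $(1+z\bar\phi)/2$. This is Bayes' rule
for one more observation at letter $j$.

For $a(x)=x^2$, we call the sum on the left $N_f(\nu)$, and the
bracket averages to $\Cov^2/(1-\bar\phi^2)$. The sum over $\phi$ is
then the second derivative of $F_{\dot\nu}$ at the conditional law
$p$ of $X_j$, in the direction $p(x)(\E[f(X_i)|X_j=x]-\bar f)$. As in
\cite{MP}, it follows that
\begin{align}
\nu\succeq\nu'\quad\Longrightarrow\quad N_f(\nu)\geq N_f(\nu')
\label{mono}
\end{align}

\subsection{Tests}
A \emph{test} consists of colors $0,\dots,m-1$, a finite set $\cW$
of words in the nonzero colors, and a family $\cA$ of subsets of
$\cW$. A \emph{strategy} is a finite set with involutions
$\pi_0,\dots,\pi_{m-1}$. We write $iw$ for the point reached from
$i$ by applying the colors of $w$ from left to right. The point $i$
\emph{passes} if $\{w\in\cW:iw=i\}\in\cA$. A strategy is
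\emph{simple} if $i,\pi_0(i),\dots,\pi_{m-1}(i)$ are distinct for
every $i$. We use the following fact.

\begin{quote}
There is an algorithm that maps a Turing machine to a test and a
rational $\kappa>0$, with two properties. If the machine halts, there
are simple strategies in which the fraction of passing points is
arbitrarily close to $1$. If it does not halt, this fraction is at
most $1-\kappa$ in every strategy.
\end{quote}

This is a restatement of the main result of \cite{BCLV,BCV}. There,
a \emph{subgroup test} is a rational distribution on finitely many
challenges. Each challenge accepts or rejects a subgroup of a
finitely generated free group according to which of finitely many
words it contains. The \emph{sofic value} is the supremum, over
actions on finite sets, of the probability that the stabilizer of a
uniform point is accepted. The result is that one can compute, from
a machine, a subgroup test and a rational $\kappa>0$ such that the
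sofic value is $1$ if the machine halts, and at most $1-\kappa$
otherwise.

To obtain our form, we first let a point pass if all challenges of
positive probability accept it, which preserves both cases. Next, we
replace each generator by a word of six new colors, and its inverse
by the reversed word. Every strategy then defines an action with the
same passing points. Conversely, given an action on $\Omega$, we
write each generator as a product of two involutions. On
$\Omega\times\mathbb{Z}_2^r$, each such involution $\pi$ is the
product of the three involutions $(\pi x,z+e)$, $(x,z+e')$ and
$(x,z+e+e')$. We use new basis vectors $e,e'$ for each $\pi$, and let
$\pi_0$ add one more basis vector. This strategy is simple and has
the same passing fraction.

\subsection{The class of channels}
Fix a test and $\kappa$. Let $\ell\geq1$ bound the lengths of the
words in $\cW$, and let $\cB$ be the set of all words of length at
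most $\ell$ in the nonzero colors. A \emph{label} is a pair
consisting of a sign, called its tag, and one of $2|\cW|+1$ names. A
\emph{table} $L$ maps $\cB$ to labels. It is \emph{admissible} if
$\{w\in\cW:L(w)=L(\emptyset)\}\in\cA$. We assume that an admissible
table exists, since otherwise no point can pass and the machine does
not halt.

On words of length less than $\ell$, define $L^-(w)=L(w)$ and
$L^c(w)=L(cw)$. For each color $c\neq0$ and each labeling $y$ of
these shorter words, choose a set $E(c,y)$ of two positive rationals
whose squares add up to $2$. Rational points are dense on this
circle, so all these numbers can be taken distinct from each other
and from $1$. Let $d\leq1$ be the least distance between any two of
them, with $1$ included.

An input symbol consists of an admissible table $L$, signs $V,V'$,
and, for each color $c$, signs $T_1^c,T_2^c$ and numbers $A^c,B^c$.
We require that $A^0$ is the tag of $L(\emptyset)$, that
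$B^0=\pm1$, and that
\begin{align}
|A^c|\in E(c,L^-),\qquad |B^c|\in E(c,L^c),\qquad c\neq0
\label{payload}
\end{align}
For a parameter $\tau$, we define
\begin{align}
T^c=T_1^cT_2^c,\qquad S^c=A^c+\tau T^c,\qquad Q^c=T^c-\tau B^c,
\qquad f_w=A^0\,\mathbf{1}\{L(w)=L(\emptyset)\}
\end{align}
Let $\cQ$ be the set of the functions $Q^c$. Let $\cP$ consist of
the functions $A^c$, $(B^c)^2-1$, $A^cA^{c'}-\mathbf{1}\{c=c'\}$ and
$f_w$, for all $c,c'$ and all $w\in\cW$. All of these functions, and
also $S^c$ and $B^c$, are bounded by $2$.

The class of BCs that we study has rational parameters, chosen in
the order of the following conditions. The notation $O(\cdot)$ hides
absolute constants. The notation $O_*(\cdot)$ hides constants that
are computable from the test and the parameters chosen before the
one displayed.
\begin{enumerate}
\item $0<\xi\leq1/20$, $m|\cB|\xi<\kappa$ and $15\ell|\cW|\xi<d^2$.
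\item $\gamma$ is a sufficiently small absolute multiple of $\xi^2$.
Further, $\delta=\gamma^5$, $k_0=\lceil80/\delta^2\rceil$,
$\Delta=mk_0$ and $\tau=\delta^2/(m\Delta)$.
\item $K\geq48/\gamma^2$ and
$(K\gamma/4)(\delta\tau^2/8)^2\geq512m^2(\Delta+1)$.
\item $\sigma=\min(\delta^3,\gamma^2\tau^2/K)$,
$\sigma_0=\sigma/(1-\sigma)$, $M=48/(\gamma\sigma\tau)^2$,
$\zeta=\gamma^2/M$ and $K'=K+6M/\zeta$.
\item $g=\sum_jb_j\Phi_{\beta_j}$ is a finite sum, with rational
$b_j$ of either sign and rational $\beta_j\leq1/4$, that is convex
on $[-2,2]$ and satisfies there
\begin{align}
\psi_\sigma(x)+\gamma^2x^2\leq g(x)\leq\psi_\sigma(x)+2\gamma^2x^2
\label{g}
\end{align}
where $\psi(x)=\gamma\big(\sqrt{x^2+\gamma^2/4}-\gamma/2\big)$ and
$\psi_\sigma(x)=\sigma^2\psi(x/\sigma)$.
\item $\rho\leq\sigma$ is small, with $1/(1-4\rho^2)\leq1+\zeta/3$.
Then $\eta$ is small, $\Lambda$ is large, $\theta$ is small with
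$\theta M,\theta K\leq1$, and $\eps$ is small, each as required
below.
\end{enumerate}

The function $\psi$ is quadratic near zero and nearly linear away
from it. Direct calculation gives
\begin{align}
0\leq\psi''\leq2,\quad|\psi'|\leq\gamma,\quad|\psi'''|\leq4/\gamma,
\quad x^2-\frac{x^4}{\gamma^2}\leq\psi(x)\leq x^2,\quad
\frac{\gamma x^2}{\gamma+|x|}\leq\psi(x)\leq\gamma|x| \label{psi}
\end{align}
To meet condition 5, take a rational polynomial $P$, of degree $r$
say, such that $P(x^2)$ is within $\gamma^2/2$ of
$\psi_\sigma''(x)+3\gamma^2$ on $[-2,2]$. For distinct and
sufficiently small $\beta_0,\dots,\beta_r$, the function
$P(x^2)/\prod_j(1-\beta_j^2x^2)$ is within $\gamma^2$ of the same
target. By partial fractions, it equals
$\sum_jb_j\Phi_{\beta_j}''(x)$, and integrating twice gives
(\ref{g}). We let $b_j^\pm=\max(\pm b_j,0)$ and
$g^\pm=\sum_jb_j^\pm\Phi_{\beta_j}$.

The weights are
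$(\lambda_1,\lambda_2,\lambda_3,\lambda_4)=(1-2\eta,1-\eta,1,1+\theta)$.
Receiver $k$ sees the $(\nu_k/\lambda_k)$-channel, where
$\mu_\beta=\sum_c\pr{S^c}{\beta}$,
$\mu_T=\Lambda\sum_c(\pr{T_1^c}{1}+\pr{T_2^c}{1})$, and
\begin{align}
\nu_4&=\lambda_4\mu_\rho\\
\nu_3&=(1-\theta M)\mu_\rho+\mu_T+\theta\sum_c\Big[(1+\zeta)M\tau^2
\pr{T^c}{1/2}+K'\pr{A^c}{\rho}+K\pr{Q^c}{\rho}\Big]\\
\chi&=\lambda_2\mu_T+\sum_c\Big[(1+2\sigma)\big(\pr{A^c}{\sigma_0}
+\theta K\tau^2\pr{B^c}{\rho}\big)+\theta K'\pr{A^c}{\rho}
+\frac{10}{\sigma}\pr{T^c}{1/2}\Big]\\
\nu_2&=\chi+\lambda_2\Lambda\pr{V}{1}
+\theta\tau^4\sum_{c,j}b_j^-\pr{VB^c}{\beta_j}\\
\nu_1&=\chi+\lambda_1\Lambda\pr{V}{1}
+\theta\tau^4\sum_{c,j}b_j^+\pr{VB^c}{\beta_j}
+\theta K\sum_{f\in\cP}\pr{f}{1/2}+\nu_0
\end{align}
The measure $\nu_0$ is specified in (\ref{nu0}) below. We take
$\eps$ small enough that a letter is unobserved with probability at
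least $1/2$ in every channel that we use.

The idea is as follows. Receiver 4 has the largest weight and gains
when the $S^c$ of two letters are correlated. Receiver 3 makes such
a correlation expensive unless each letter also copies the $A^c$ of
the other into its own $B^c$. Receivers 1 and 2 charge the cost $g$
for what other letters reveal about $B^c$. Per unit of variance,
this cost is lowest when $B^c$ is an exact copy taken from a single
letter. By (\ref{payload}), exact copies force the tables of the two
letters to agree.

We now verify that the BC is less noisy. Define
\begin{align}
G_4(x,z)&=(1+\zeta)M\tau^2\Phi_{1/2}(z)+K'\Phi_\rho(x)
-M\Phi_\rho(x+\tau z)\\
G_3(x,y,z)&=(1+2\sigma)\big[\Phi_{\sigma_0}(x)
+\theta K\tau^2\Phi_\rho(y)\big]
+\big(10/\sigma-\theta(1+\zeta)M\tau^2\big)\Phi_{1/2}(z)\nonumber\\
&\quad-(1-\theta M)\Phi_\rho(x+\tau z)-\theta K\Phi_\rho(z-\tau y)
\end{align}
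We have $\Phi_\beta''\geq2$, $\Phi_{1/2}''(z)\geq2+z^2/2$, and
$\Phi_\rho''\leq2(1+\zeta/3)$ on $[-2,2]$. We bound the Hessians of
the negative terms by $(u+u')^2\leq(1+a)u^2+(1+1/a)u'^2$. With
$a=\sigma$, this shows that $G_3$ is convex. With $a=\zeta/3$, it
shows that $G_4-M\tau^2z^4/24-Kx^2$ is convex; being even and zero
at the origin, this function is also non-negative. Now
\begin{align}
F_{\nu_3}-F_{\mu_\rho}&=F_{\mu_T}+\theta\sum_c
\big[G_4(\bar A^c,\bar T^c)+K\Phi_\rho(\bar Q^c)\big]\label{F34}\\
F_\chi-F_{\nu_3}&=-\eta F_{\mu_T}
+\sum_cG_3(\bar A^c,\bar B^c,\bar T^c)\label{F23}
\end{align}
Equation (\ref{F34}) gives $\nu_3\succeq\nu_4/\lambda_4$. Equation
(\ref{F23}) gives $\nu_2/\lambda_2\succeq\nu_3$, since the terms in
$\mu_T$ cancel after division by $\lambda_2$. Finally,
$\nu_1/\lambda_1\succeq\nu_2/\lambda_2$, since the terms in
$\pr{V}{1}$ cancel and
$g^+/\lambda_1-g^-/\lambda_2=g/\lambda_1+(1/\lambda_1-1/\lambda_2)g^-$
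is convex.

It remains to define $\nu_0$. Its only role is to cancel a term that
is linear in the input distribution; a related device appears in
\cite{HLL}. Let $(e_1,e_2,e_3)=\nabla G_3(0,0,1)$ and
$\omega(X)=\sum_cT^c(e_1A^c+e_2B^c)$. For each value of the part of
$X$ other than $V'$, the measure $\nu_0$ has one probe, equal to
$V'$ times the indicator of that value. For a large enough rational
$v_1$, we can give these probes non-negative rational masses such
that
\begin{align}
\Big|\sum_\phi\nu_1(\phi)\Phi(\phi(x))-v_1-\omega(x)\Big|\leq\eps^2,
\qquad x\in\cX \label{nu0}
\end{align}

\section{The Outer Bound (Converse)}
Throughout this section, we assume that the passing fraction is at
most $1-\kappa$ in every strategy. We fix a scheme of any length $n$
and bound $J$. With $D_k=D_{\nu_k/\lambda_k}$, we can write
(\ref{J}) as
\begin{align}
J=\lambda_1D_1(U_1)+\sum_{k=2}^4\big[\lambda_kD_k(U_k)
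-\lambda_{k-1}D_{k-1}(U_k)\big]-\lambda_4D_4(U_5) \label{JD}
\end{align}

\subsection{Reduction to posterior means}
We first record four inequalities, valid for every distribution on
$\cX$. Let $v_2=\eta\Lambda\Phi_1(1)$,
$v_3=m\big(2\eta\Lambda\Phi_1(1)-G_3(0,0,1)\big)$ and
$v=v_1+v_2+v_3$. For $\Lambda$ large enough, uniformly in $\theta$,
\begin{align}
F_{\nu_2}-F_{\nu_1}&\leq v_2-\theta\tau^4\sum_c\big[
\psi_\sigma(\bar B^c)+\gamma^2(\bar B^c)^2\big]
-\theta K\sum_{f\in\cP}\bar f^2\label{p2}\\
F_{\nu_3}-F_{\nu_2}&\leq v_3-\bar\omega\label{p3}\\
F_{\nu_3}-F_{\mu_\rho}&\geq\theta\sum_c\Big[
\frac{M\tau^2}{24}(\bar T^c)^4+K(\bar A^c)^2+K(\bar Q^c)^2\Big]
\label{p4}\\
\Phi_\rho(\bar S^c)-\frac{M\tau^2}{24}(\bar T^c)^4-K(\bar A^c)^2
-\frac K2(\bar Q^c)^2&\leq\tau^4\Big[\psi_\sigma(\bar B^c)
+\frac{\gamma^2}{2}(\bar B^c)^2\Big]\label{p5}
\end{align}

For (\ref{p2}), the probe $V$ contributes
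$\eta\Lambda\Phi_1(\bar V)\leq v_2-\eta\Lambda(1-|\bar V|)$, and the
probes of $VB^c$ contribute $-\theta\tau^4g(\overline{VB^c})$. The
mean $\overline{VB^c}$ is within $2(1-|\bar V|)$ of $\pm\bar B^c$,
and $g$ is even and Lipschitz. Hence, for large $\Lambda$, we may
replace $\overline{VB^c}$ by $\bar B^c$ and apply (\ref{g}).

For (\ref{p3}), we bound $G_3$ below by its tangent plane at
$(0,0,1)$ if $\bar T^c\geq0$, and at $(0,0,-1)$ otherwise. Since
$G_3$ is even, this gives
\begin{align}
G_3(\bar A^c,\bar B^c,\bar T^c)\geq G_3(0,0,1)
+\overline{T^c(e_1A^c+e_2B^c)}-(2|e_1|+2|e_2|+|e_3|)(1-|\bar T^c|)
\end{align}
We have $1-|\bar T^c|\leq(1-|\bar T_1^c|)+(1-|\bar T_2^c|)$. By
(\ref{Phi}), the term $\eta F_{\mu_T}$ of (\ref{F23}) absorbs the
last term above when $\Lambda$ is large. Together with
$F_{\nu_2}\geq F_\chi$, this proves (\ref{p3}). Inequality
(\ref{p4}) follows from (\ref{F34}).

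For (\ref{p5}), we drop the color, and let $y=\bar T/\tau$,
$r=\bar B$ and $a=\gamma^2/6$. Then $\bar S=\bar A+\tau^2y$ and
$\bar Q=\tau(y-r)$, and
\begin{align}
\Phi_\rho(\bar S)-K\bar A^2-\frac{M\tau^2}{24}\bar T^4
&\leq\tau^4\Big[(1+a)y^2-\frac{2y^4}{(\gamma\sigma)^2}\Big]
\label{s1}\\
&\leq\tau^4(1+a)\psi_\sigma(y)\label{s2}\\
&\leq\tau^4\big[\psi_\sigma(r)+3ar^2+(4/a)(y-r)^2\big]\label{s3}
\end{align}
where (\ref{s1}) follows from
$\Phi_\rho(\bar S)\leq(1+a/3)\bar S^2\leq(1+a)\tau^4y^2+(6/a)\bar A^2$
and the value of $M$, (\ref{s2}) follows from (\ref{psi}), and
(\ref{s3}) follows from
$\psi_\sigma(y)\leq\psi_\sigma(r)+2|r||y-r|+(y-r)^2$. Since
$K\geq8/a$, we obtain (\ref{p5}).

We now apply these inequalities to (\ref{JD}). By (\ref{nu0}), the
first term is at most $\eps\sum_i\E[v_1+\omega(X_i)]+n\eps^3$. The
last term is non-positive. For $k=2,3$, (\ref{thin}) and
(\ref{deriv}) give
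\begin{align}
\lambda_kD_k(U_k)-\lambda_{k-1}D_{k-1}(U_k)
&\leq\lambda_k\big[D_{\nu_k/\lambda_k}(U_k)
-D_{\nu_{k-1}/\lambda_k}(U_k)\big]\nonumber\\
&=\eps\int_0^1\sum_i\E(F_{\nu_k}-F_{\nu_{k-1}})
\big(p_i^{U_k,\nu(s)}\big)ds \label{lev}
\end{align}
where $\nu(s)=(s\nu_k+(1-s)\nu_{k-1})/\lambda_k$. For $k=3$, we use
(\ref{p3}), and the terms in $\omega$ cancel.

For $k=2$, we use (\ref{p2}) and note that $\nu(s)\geq\chi$. The
$\mu_\sigma$-channel is a degraded version of the $\chi$-channel.
Indeed, the probe $\sigma S^c$ is obtained by applying $\sigma_0A^c$
with probability $1-\sigma$ and $\tau T^c$ with probability
$\sigma$, and forgetting which was applied. The probe $\tau T^c$ is
a noisier version of $T^c/2$, and $\chi$ has enough mass on both
$\sigma_0A^c$ and $T^c/2$. The penalties in (\ref{p2}) are convex,
so we may evaluate them at $p_i^{U_4,\mu_\sigma}$.

For $k=4$, we write the bracket in (\ref{JD}) as
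$\theta D_4+(D_4-D_3)$. By (\ref{deriv}), it equals
\begin{align}
\eps\int_0^1\sum_i\Big[\theta\,\E F_{\mu_\rho}
\big(p_i^{U_4,t\mu_\rho}\big)-\E(F_{\nu_3}-F_{\mu_\rho})
\big(p_i^{U_4,t\mu_\rho+(1-t)\nu_3}\big)\Big]dt
\end{align}
We apply (\ref{p4}) to the second term. Since
$t\mu_\rho+(1-t)\nu_3\succeq\mu_\rho$, (\ref{mono}) allows us to
evaluate half of the penalty on $Q^c$ at $\mu_\rho$. By Jensen's
inequality, we evaluate the remaining penalties at $t\mu_\rho$, and
then use (\ref{p5}).

To collect these bounds, let $\Psi(\nu)$ be the sum over $i$ and $c$
of $\E\psi_\sigma(\bar B^c)$, with the mean taken under
$p_i^{U_4,\nu}$. Let
\begin{align}
\Xi=\frac{J-n\eps v}{\theta\tau^4\eps^2},\qquad
\Pi=\frac1\eps\bigg[\frac{\gamma^2}{2}\sum_cN_{B^c}(\mu_\rho)
+\frac K2\sum_{f\in\cP\cup\cQ}N_f(\mu_\rho)\bigg] \label{Xi}
\end{align}
Using $\mu_\sigma\succeq\mu_\rho\succeq t\mu_\rho$ in (\ref{mono}),
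and taking $\eps\leq\theta\tau^4\gamma^2$, we obtain
\begin{align}
\Xi\leq\frac1\eps\int_0^1\big[\Psi(t\mu_\rho)-\Psi(\mu_\sigma)\big]dt
-\Pi+n\gamma^2 \label{red}
\end{align}

\subsection{Reduction to covariances}
The two terms in the integral of (\ref{red}) involve different
observations. We pass from one to the other gradually, which is a
continuous form of the letter-by-letter exchange in
\cite[Lemma 1]{NW}. Let $t'=1-\gamma+\gamma t$, so that
$t\leq t'\leq1$, and let
\begin{align}
\nu_{s,t}=(1-s)t\,\mu_\rho+st'(1-\sigma)\mu_\sigma,\qquad
0\leq s,t\leq1
\end{align}
Then $\nu_{0,t}=t\mu_\rho$,
$\Psi(\nu_{1,t})\leq\Psi(\mu_\sigma)$, and
$\mu_\rho\succeq\nu_{s,1}$.

Draw $s$ and $t$ uniformly, and pass $X^n$ through the
$\nu_{s,t}$-channel. For the rest of this section, means and
covariances refer to the law of $X^n$ given $U_4$ and all outputs of
this channel. Let $p_0=1-O_*(\eps)$ be the probability that a given
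letter is unobserved. Being unobserved is independent of everything
else. Therefore, each sum over $i\neq j$ in (\ref{gen}) equals
$p_0^{-2}$ times the expected sum over pairs of unobserved letters,
and all of these terms refer to the same conditional law.

A \emph{port} is a pair $\alpha=(i,c)$. We write $A_\alpha$ for
$A^c(X_i)$, and similarly for the other functions. For ports
$\alpha,\alpha'$ of distinct unobserved letters, let
$\Gamma_{\alpha\alpha'}=\Cov(B_\alpha,S_{\alpha'})$, so that
$|\Gamma_{\alpha\alpha'}|\leq4$. For $\beta\in\{\rho,\sigma\}$,
define
\begin{align}
h_\beta&=\frac{2}{\beta^2}\,\E_Z\bigg[\psi_\sigma\bigg(\bar B_\alpha
+\frac{Z\beta\Gamma_{\alpha\alpha'}}{1+Z\beta\bar S_{\alpha'}}\bigg)
-\psi_\sigma(\bar B_\alpha)\bigg],\qquad
x_{\alpha\alpha'}=t\,h_\rho-t'(1-\sigma)h_\sigma
\end{align}
where $Z$ has mean $\beta\bar S_{\alpha'}$. By (\ref{gen}), applied
along $s$, the first term of (\ref{red}) is at most
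$\E\big[p_0^{-2}\sum x_{\alpha\alpha'}\big]$.

We call an unobserved letter $i$ \emph{atypical} if some $f$ in
$\cP$, or some $f=B^c$, has $|\E f(X_i)|>\sigma\delta^3$. We call a
pair of unobserved letters \emph{faulty} if, in one of its two
orders $(i,j)$, we have
$|\Cov(f(X_i),S^c(X_j))|>\delta\tau^2/8$ for some $c$ and some
$f\in\cP\cup\cQ$. Let $n_a$ and $n_f$ be the numbers of atypical
letters and faulty pairs.

The penalty $\Pi$ controls both numbers. First,
$N_f(\mu_\rho)\geq N_f(\nu_{s,t})$ by (\ref{mono}). Second,
$\partial_t\nu_{s,t}=(1-s)\mu_\rho+s\gamma(1-\sigma)\mu_\sigma$ and
$1-s+s\gamma\geq\gamma$, so that (\ref{gen}), applied along $t$,
gives
\begin{align}
N_f(\mu_\rho)\geq\int_0^1N_f(\nu_{s,1})ds\geq\eps\gamma\,\E\bigg[
p_0^{-2}\sum_{i\neq j}\sum_c\Cov(f(X_i),S^c(X_j))^2\bigg]
\end{align}
with $i,j$ unobserved. We use each of these two bounds on half of
$\Pi$. With condition 3 and $p_0\geq1/2$, we get
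$\Xi\leq\E[p_0^{-2}\Theta]+n\gamma^2$, where
\begin{align}
\Theta=\sum_{\alpha,\alpha'}\Big(x_{\alpha\alpha'}
-\frac{\gamma^3}{4}\Gamma_{\alpha\alpha'}^2\Big)
-512m^2(\Delta+1)\,n_f
-\frac{\gamma^2\sigma^2\delta^6}{16\eps}\,n_a \label{Theta}
\end{align}

We need three estimates of $x=x_{\alpha\alpha'}$ in terms of
$\Gamma=\Gamma_{\alpha\alpha'}$. Since $0\leq\psi_\sigma''\leq2$, we
have $0\leq h_\beta\leq2\Gamma^2/(1-4\beta^2)$, and therefore
\begin{align}
x\leq64 \label{x1}
\end{align}
Next, $|\psi_\sigma'''|\leq4/(\gamma\sigma)$, so Taylor's formula
gives
$h_\beta=\big(\psi_\sigma''(\bar B_\alpha)+O(\sigma+|\Gamma|/\gamma)\big)\Gamma^2$
for both values of $\beta$. Since $t\leq t'$,
\begin{align}
x\leq O(\gamma^4)\Gamma^2\qquad\text{if }|\Gamma|\leq\delta
\label{x2}
\end{align}
Finally, if the letter of $\alpha$ is not atypical, then
$|\bar B_\alpha/\sigma|\leq\delta^3$. Since $\psi$ is even and
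$\gamma$-Lipschitz, $h_\sigma=2\psi(\Gamma)+O(\delta^3)$. Thus, for
such $\alpha$,
\begin{align}
x\leq2\big(t\Gamma^2-t'\psi(\Gamma)\big)+O(\delta)\Gamma^2\qquad
\text{if }|\Gamma|>\delta \label{x3}
\end{align}
The error terms in (\ref{x2}) and (\ref{x3}) are absorbed by the
term $\gamma^3\Gamma^2/4$ in (\ref{Theta}). In particular, weak
correlations gain nothing, however many of them there are.

\subsection{Counting the strong correlations}
We call two unobserved letters \emph{adjacent} if
$|\Gamma_{\alpha\alpha'}|>\delta$ for a port $\alpha$ of one and a
port $\alpha'$ of the other. Since $S^c=A^c+\tau Q^c+\tau^2B^c$, the
ports of a non-faulty pair satisfy
$|\Cov(S_\alpha,S_{\alpha'})-\tau^2\Gamma_{\alpha\alpha'}|\leq\delta\tau^2/4$,
in both orders. Hence,
\begin{align}
|\Cov(S_\alpha,S_{\alpha'})|\leq5\tau^2,\qquad
|\Gamma_{\alpha\alpha'}-\Gamma_{\alpha'\alpha}|\leq\delta/2
\label{sym}
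\end{align}

We claim that a letter cannot have $\Delta$ neighbors which,
together with it, contain no faulty pair. Otherwise, by (\ref{sym})
and the pigeonhole principle, one of its ports $\alpha$ has
$|\Gamma_{\alpha\alpha'}|>\delta/2$ for $k_0$ ports $\alpha'$ of
distinct neighbors. A suitably signed sum of these $S_{\alpha'}$ has
covariance greater than $k_0\delta/2$ with $B_\alpha$. Its variance
is at most $4k_0+5\tau^2k_0^2\leq5k_0$. The Cauchy--Schwarz
inequality then gives $k_0<80/\delta^2$, which is false.

For an unobserved letter $i$, let $u(i)$ be one plus the number of
faulty pairs containing $i$, plus one more if $i$ is atypical. We
call $i$ \emph{clean} if $u(i)=1$. Consider the neighbors $j$ of $i$
with $u(j)\leq u(i)$. Fewer than $u(i)$ of them form a faulty pair
with $i$. From the others, greedy selection extracts a set with no
faulty pair that contains at least a fraction $1/u(i)$ of them. By
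the claim, there are thus at most $(\Delta+1)u(i)$ such neighbors.
Counting each adjacent pair at an end with the larger $u$, we find
that the number of adjacent pairs that are not both clean is at most
\begin{align}
\sum_{i:\,u(i)\geq2}(\Delta+1)u(i)\leq2(\Delta+1)(2n_f+n_a)
\end{align}
By (\ref{x1}), each of these pairs contributes at most $128m^2$ to
(\ref{Theta}). For small $\eps$, the last two terms of (\ref{Theta})
cover all of them. Therefore,
\begin{align}
\Theta\leq2\sum_\alpha y_\alpha,\qquad
y_\alpha=\sum_{\alpha'\in\mathcal{N}(\alpha)}
\big(t\Gamma_{\alpha\alpha'}^2-t'\psi(\Gamma_{\alpha\alpha'})\big)
\label{ysum}
\end{align}
Here, if $\alpha$ belongs to a clean letter, $\mathcal{N}(\alpha)$
is the set of ports $\alpha'$ of other clean letters with
$|\Gamma_{\alpha\alpha'}|>\delta$. For all other ports,
$\mathcal{N}(\alpha)$ is empty.

By the claim, $|\mathcal{N}(\alpha)|\leq m\Delta$. The covariance
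matrix of the $S_{\alpha'}$, $\alpha'\in\mathcal{N}(\alpha)$, is
entrywise within $O(\tau)$ of the identity. For entries between
different letters, this is (\ref{sym}). For entries within a letter,
it holds because the functions in $\cP$ have means at most
$\sigma\delta^3\leq\tau$ in absolute value. For the same reason,
$\E B_\alpha^2\leq1+\tau$. Bessel's inequality now gives
\begin{align}
\sum_{\alpha'\in\mathcal{N}(\alpha)}\Gamma_{\alpha\alpha'}^2
\leq1+O(m\Delta\tau)\leq1+\delta \label{bessel}
\end{align}
Let $r_\alpha$ be the largest $|\Gamma_{\alpha\alpha'}|$ in this
sum, or zero if the sum is empty. We call $\alpha$ \emph{matched} if
$r_\alpha>1-\xi$. By (\ref{psi}), (\ref{bessel}) and
$t'\geq1-\gamma$,
\begin{align}
y_\alpha\leq(1+\delta)\bigg(t-\frac{(1-\gamma)\gamma}
{\gamma+r_\alpha}\bigg)^{\!+}\leq O(\gamma^2)+
\begin{cases}(t-\gamma)^+,&\alpha\text{ matched}\\
(t-\gamma-\gamma\xi)^+,&\text{otherwise}\end{cases}\label{y}
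\end{align}

\subsection{From matched ports to a strategy}
We next show that, for every value of the conditioning, at least
$\xi mn$ ports are not matched. Suppose otherwise.

We say that two ports of distinct clean letters are \emph{linked} if
both $|\Gamma_{\alpha\alpha'}|$ and $|\Gamma_{\alpha'\alpha}|$ are
at least $1-2\xi$. By (\ref{sym}), every matched port is linked. By
(\ref{bessel}), no port is linked twice. For linked ports, the
second moments of $B_\alpha$ and $A_{\alpha'}$ are at most $1+\tau$,
and $|\E B_\alpha A_{\alpha'}|\geq1-2\xi-O(\tau)$. Thus,
$\E(B_\alpha\pm A_{\alpha'})^2\leq5\xi$ for one choice of sign, and
\begin{align}
\Pr\big(|B_\alpha|\neq|A_{\alpha'}|\big)\leq5\xi/d^2<1 \label{copy}
\end{align}
Different colors use different magnitudes, so linked ports have the
same color. We define $\pi_c(i)=j$ if $(i,c)$ and $(j,c)$ are
linked, and $\pi_c(i)=i$ if $(i,c)$ is not linked. These are
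involutions of $\{1,\dots,n\}$, and so they form a strategy.

For all but at most $|\cB|\xi mn<\kappa n$ letters $i$, all ports of
the letters $iw$, $w\in\cB$, are linked. We fix such an $i$, write
$L_j$ for the table in $X_j$, and let $e=5\ell\xi/d^2$. By
(\ref{payload}) and (\ref{copy}), each step $j\to\pi_c(j)$ along a
word satisfies $L_j^c=L_{\pi_c(j)}^-$, except with probability
$5\xi/d^2$. By induction on the length of $w$,
\begin{align}
\Pr\big(L_i(w)\neq L_{iw}(\emptyset)\big)\leq e,\qquad w\in\cW
\label{hol}
\end{align}
If $iw=i$, this says that $L_i(w)=L_i(\emptyset)$ with probability
at least $1-e$. If $iw=j\neq i$, then $f_w(X_i)A^0(X_j)=1$ whenever
$L_i(\emptyset)=L_i(w)=L_j(\emptyset)$. Hence,
\begin{align}
\Pr\big(L_i(w)=L_i(\emptyset)\big)
&\leq\E\big[f_w(X_i)A^0(X_j)\big]+2e\label{t1}\\
&\leq O(\tau)+2e\leq3e\label{t2}
\end{align}
where (\ref{t1}) follows from (\ref{hol}), and (\ref{t2}) follows
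because $i$ and $j$ are clean, $f_w\in\cP$, and
$|S^0-A^0|=\tau$. Since $3e|\cW|<1$ by condition 1, with positive
probability
\begin{align}
\{w\in\cW:L_i(w)=L_i(\emptyset)\}=\{w\in\cW:iw=i\}
\end{align}
Every input has an admissible table, so $i$ passes. The passing
fraction therefore exceeds $1-\kappa$, contrary to our assumption.

We conclude from (\ref{ysum}) and (\ref{y}) that
\begin{align}
\Theta\leq2mn\big[(1-\xi)(t-\gamma)^++\xi(t-\gamma-\gamma\xi)^+
+O(\gamma^2)\big]
\end{align}
We integrate over $t$, using $\int_0^1(t-z)^+dt=(1-z)^2/2$, and take
$\eps$ so small that $p_0^{-2}\leq1+\gamma^2$. This gives
$\Xi\leq mn\big(1-2\gamma-2\gamma\xi^2+O(\gamma^2)\big)$. None of the
requirements on the parameters involved $n$. Hence, if the machine
does not halt,
\begin{align}
C_\lambda\leq\eps v+\theta\tau^4\eps^2m
\big(1-2\gamma-2\gamma\xi^2+O(\gamma^2)\big) \label{outer}
\end{align}

\section{An Achievable Region}
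Consider a simple strategy on $n$ points, which we identify with the
$n$ letters of a block. It defines a simple $m$-regular graph with
one edge of each color at every letter. We first assume that every
point passes.

Give names to the letters so that $i$ and $iw$ have different names
whenever $w\in\cW$ and $iw\neq i$. Greedy coloring does this with
$2|\cW|+1$ names. Give each letter an independent uniform tag, and
let $L_i(w)$ be the label of $iw$. Then $L_i(w)=L_i(\emptyset)$ if
and only if $iw=i$, for $w\in\cW$. Thus $L_i$ is admissible, and
$L_i^c=L_{\pi_c(i)}^-$.

All the following random choices are uniform and independent. We let
$A_i^0$ be the tag of $i$. For $c\neq0$, we draw $A_i^c$ from the
four numbers whose magnitudes lie in $E(c,L_i^-)$. For each edge
$\{i,j\}$ of color $c$, we draw a sign $P_{ij}$ and a sign $T_i^c$
at one end, and set
\begin{align}
T_j^c=P_{ij}T_i^c,\qquad B_i^c=P_{ij}A_j^c,\qquad B_j^c=P_{ij}A_i^c
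\end{align}
Finally, we draw $T_1^c$, $V$ and $V'$ at every letter, and put
$T_2^c=T^cT_1^c$. The auxiliary random variables are
\begin{align}
U_4=(\text{all }P_{ij}),\qquad
U_3=(U_4,\text{all }T_1^c,T_2^c),\qquad U_2=(U_3,\text{all }V)
\end{align}
The signs $P_{ij}$ play the role of the uniform input in \cite{LU}.
They make the outputs of receiver 4 pairwise independent, and the
information quantities conditioned on them do not depend on their
values. In the same way, the split $T^c=T_1^cT_2^c$ hides $T^c$ from
the probes of $\mu_T$ given $U_4$, and $V$ hides $B^c$ from the
probes of $VB^c$ given $U_3$.

Let $U$ be one of $U_2,\dots,U_5$. Given $U$, sets of letters at
graph distance more than $2\ell+2$ from each other are independent.
We group the observed letters into clusters by joining those within
this distance. The divergence $D_k(U)$ is additive over clusters.
For each cluster, it is the sum of the single-letter divergences and
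of a total correlation, which is at most $\ln2$ per letter. The
expected number of letters in clusters of three or more is
$nO_*(\eps^3)$. Therefore,
\begin{align}
\lambda_kD_k(U)&=\eps\sum_i\E F_{\nu_k}(p_{X_i|U})
+\frac{\eps^2}{\lambda_k}I_k(U)+nO_*(\eps^3)\label{exp}\\
I_k(U)&=\sum_{i<j}\sum_{\phi,\phi'}\nu_k(\phi)\nu_k(\phi')
I(Z_i;Z_j|U)
\end{align}
where $Z_i$ and $Z_j$ are the results of applying $\phi$ to $X_i$
and $\phi'$ to $X_j$.

We substitute (\ref{exp}) in (\ref{JD}) and start with the terms of
order $\eps$. Since $\E\omega(X_i)=0$, the first term of (\ref{JD})
is $n\eps v_1+nO(\eps^3)$. Given $U_2$, the sign $V$ is known, while
$VB^c$, the functions in $\cP$ and the probes of $\nu_0$ have mean
zero. Given $U_3$, the signs $T_1^c,T_2^c$ are known, while
$A^c,B^c,V$ and $VB^c$ have mean zero. Given $U_4$, all probes of
$\nu_3$ and $\nu_4$ have mean zero. Hence, the terms of order $\eps$
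add up to $n\eps v$.

We turn to the terms of order $\eps^2$. Two signs are independent if
they are uncorrelated. A pair $\pr{f}{\beta}$, $\pr{f'}{\beta'}$
with zero means and covariance $x$ contributes
$2\Phi_{\beta\beta'}(x)$ to $I_k$. With arbitrary means, it
contributes at least $2x^2$, by Pinsker's inequality.

The probes of $\mu_T$, $\pr{V}{1}$ and $\nu_0$, and the probes of
$T^c$ in $\chi$, contribute nothing. In every term in which they
appear, they are either known or independent of the other letters.
Pairs of probes that both carry a factor $\theta$ contribute
$nO_*(\theta^2)$ in total. In every remaining pair, one of the two
probes is a multiple of $S^c$, at receivers 3 and 4, or of $A^c$, at
receivers 1 and 2.

The function $A_j^c$ is uncorrelated with every $f(X_i)$, $f\in\cP$,
$i\neq j$. For $c\neq0$, this is because the sign of $A_j^c$ is
independent of $f(X_i)$. For $c=0$, it is because $f(X_i)$ has mean
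zero given all tags other than that of $i$. The only nonzero
covariances left are between the two ports of an edge. For an edge
$\{i,j\}$, dropping the color, we have
\begin{align}
\Cov(S_i,S_j|U_4)&=P_{ij}\tau^2,&\Cov(T_i,S_j|U_4)&=P_{ij}\tau,&
\Cov(Q_i,S_j|U_4)&=0\\
\Cov(Q_i,S_j|U_3)&=-P_{ij}\tau,&\Cov(B_i,A_j|U_3)&=P_{ij},&
\Cov(V_iB_i,A_j|U_3)&=0
\end{align}
Also $\Cov(S_i,S_j)=0$, $\Cov(B_i,A_j|U_2)=P_{ij}$ and
$\Cov(V_iB_i,A_j|U_2)=V_iP_{ij}$. Thus, $I_4(U_5)=0$. Per edge, and
up to $O_*(\theta^2)$, the other terms are
\begin{align}
I_4(U_4)&=2\lambda_4^2\Phi_{\rho^2}(\tau^2)\\
I_3(U_4)&=2(1-2\theta M)\Phi_{\rho^2}(\tau^2)
+4\theta(1+\zeta)M\tau^2\Phi_{\rho/2}(\tau)\\
I_3(U_3)&\geq4\theta K\tau^2\\
I_2(U_3)&=\theta b,\qquad\text{where }
b=4(1+2\sigma)^2K\tau^2\Phi_{\rho\sigma_0}(1)\\
I_2(U_2)&=\theta b+4\theta\tau^4(1+2\sigma)g^-(\sigma_0)/\sigma_0^2\\
I_1(U_2)&=\theta b+4\theta\tau^4(1+2\sigma)g^+(\sigma_0)/\sigma_0^2
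\end{align}
The coefficient of $\eps^2$ in $J$ is
$\sum_{k=2}^4\big[I_k(U_k)/\lambda_k-I_{k-1}(U_k)/\lambda_{k-1}\big]$.
We divide it by $\theta$ and by the number of edges. As
$\theta\to0$, then $\eta\to0$, and then $\rho\to0$, the lower bound
given by the expressions above tends to
\begin{align}
\tau^4\bigg[2-4\zeta M-4(1+2\sigma)\frac{g(\sigma_0)}{\sigma_0^2}
\bigg]-16\sigma(1+\sigma)K\tau^2
\geq\tau^4\big[2-4\gamma-O(\gamma^2)\big] \label{limit}
\end{align}
where (\ref{limit}) follows from condition 4 and from
$g(\sigma_0)\leq(\gamma+2\gamma^2)\sigma_0^2$, which is a consequence
of (\ref{g}) and (\ref{psi}). We choose $\rho,\eta,\theta$ and $\eps$
in condition 6 so that all remaining errors are at most
$\gamma^2\tau^4$ on this scale. These choices do not depend on the
strategy. There are $mn/2$ edges, and so
$\Xi\geq mn\big(1-2\gamma-O(\gamma^2)\big)$.

If some points fail, we carry out the same calculation with their
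inadmissible tables, for which the probes are still defined, and
then replace those letters by a fixed symbol of $\cX$. Each
replacement changes $J$ by at most a constant that depends only on
the channel. The effect on $J/n$ therefore vanishes with the failing
fraction. Hence, if the machine halts, the capacity region contains
rates that give
\begin{align}
C_\lambda\geq\eps v+\theta\tau^4\eps^2m
\big(1-2\gamma-O(\gamma^2)\big) \label{inner}
\end{align}

\section{The Capacity Region}
In this section, we compare the outer bound (\ref{outer}) with the
achievable value (\ref{inner}). The constants in their $O(\gamma^2)$
terms are absolute. Since $\gamma$ is a small multiple of $\xi^2$,
both terms are at most $\gamma\xi^2/2$ in absolute value. Let
\begin{align}
C_0=\eps v+\theta\tau^4\eps^2m(1-2\gamma-\gamma\xi^2),\qquad
\epsilon_0=\theta\tau^4\eps^2m\gamma\xi^2/2
\end{align}
Then
\begin{align}
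C_\lambda&\geq C_0+\epsilon_0\qquad\text{if the machine halts}\\
C_\lambda&\leq C_0-\epsilon_0\qquad\text{if it does not}
\end{align}

Every requirement on the parameters is an inequality between
explicit computable quantities, and can be met with room to spare.
Thus, from a Turing machine, we can compute the rational transition
probabilities of the BC, the rational weights, the rational number
$\epsilon_0$, and $C_0$ to any precision. An algorithm that
approximates $C_\lambda$ to any given accuracy would therefore
decide the halting problem.

A fixed accuracy does not help. The $N$-letter extension of a less
noisy BC is again a less noisy BC with finite alphabets and rational
transition probabilities, and its capacity region is $N$ times the
original one. Knowing this region to within one bit per receiver
determines the original $C_\lambda$ to within $O(1/N)$, and we may
take $N$ much larger than $1/\epsilon_0$.

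Therefore, we conclude the following. \emph{There is no algorithm
that, given a four-receiver less noisy BC with finite alphabets and
rational transition probabilities, approximates its capacity region
to within one bit per receiver, or to within any other fixed number
of bits.} Adding receivers with constant outputs extends this to any
fixed number of receivers greater than four. With at most three
receivers, the region is the superposition coding region with
bounded auxiliary alphabets \cite{KM,NW}, and it can be computed to
any accuracy.

\section{Examples}
In this section, we give three examples of descriptions of the
capacity region that our result excludes.

\subsection{Example 1}
Consider superposition coding over blocks of $n$ letters. For given
weights, its value is the maximum of $J/n$ over schemes of length
$n$. By Carath\'eodory's theorem, it suffices that each value of
$U_{k+1}$ splits into at most $|\cX|^n+1$ values of $U_k$, for
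$k=2,3,4$. This maximum is therefore computable. Hence, for every
$n$, there is a four-receiver less noisy BC whose capacity region is
more than one bit away from the $n$-letter superposition coding
region. The same holds if $n$ is any computable function of the
channel.

\subsection{Example 2}
Consider any formula that expresses $C_\lambda$ through finitely
many maxima and minima, over conditional distributions of auxiliary
random variables, of a linear combination of entropies with
computable coefficients. If the auxiliary alphabets have computable
size bounds, the formula can be evaluated by a grid search. Hence,
no such formula is correct for all four-receiver less noisy BCs,
even up to an additive constant. This does not conflict with the
first-order characterization in \cite{LiFO}, whose auxiliary random
variables have no cardinality bounds.

\subsection{Example 3}
Consider any algorithm that generates a sequence of upper bounds on
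$C_\lambda$, for instance by introducing more and more auxiliary
receivers as in \cite{GN}. The values in Example 1 have supremum
$C_\lambda$. If the upper bounds had infimum $C_\lambda$ for every
channel, then running the two sequences until they are close would
compute $C_\lambda$. Hence, every such sequence stays bounded away
from $C_\lambda$ for some four-receiver less noisy BC and some
weights.

\section{Conclusion}
We have shown that the capacity region of the less noisy BC, which
has a single-letter form for up to three receivers, cannot be
approximated by any algorithm once there are four. The proof uses
uniform group elements to separate the layers of the code, and shows
that the best codes for the resulting channels must describe finite
graphs that pass a given local test. The alphabets in our
construction grow with the test, so the question remains open for
small fixed alphabets, such as binary inputs.

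\end{document}
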